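# Langlands duality for the SL₂ and PGL₂ skein modules of every closed 3-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Langlands duality conjecture of Ben-Zvi, Gunningham, Jordan and Safronov for the pair $(SL_2,PGL_2)$: the two generic skein modules of any closed oriented 3-manifold have the same dimension. The duality is implemented by a bimodule of distributions built from the quantum dilogarithm. We also show that the conjectured analogue for Donaldson–Thomas cohomology is false, as is the conjectured identification of skein modules with Donaldson–Thomas cohomology.

## 1. Introduction

Kapustin and Witten [KW] explained geometric Langlands duality as S-duality of twisted $N=4$ gauge theory. Elliott and Yoo [EY] constructed the classical twisted theories in derived algebraic geometry. The duality itself concerns the quantum theories. At a generic parameter, the state space of a closed 3-manifold is modelled by its skein module. Ben-Zvi, Gunningham, Jordan and Safronov therefore conjectured that Langlands dual groups have skein modules of the same generic dimension [J, Conjecture 1.1].

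**Previous results.** The conjecture has been confirmed on special manifolds by computing both sides separately. The principal cases are $\Sigma_g\times S^1$ for $(SL_2,PGL_2)$ and the 3-torus for groups of type A; see [J], which uses [GM, DW, GJV]. Finite-dimensionality for $SL_2$ is proved in [GJS, BD, JR]. Pei [P] predicts on physical grounds that the conjecture can fail outside type A. To my knowledge, it was not known for all 3-manifolds for any pair of non-isomorphic dual semisimple groups.

Let $A\in\mathbb C^\times$ not be a root of unity, and put $q=A^4$. The Temperley–Lieb category with loop value $-A^2-A^{-2}$ completes to a semisimple ribbon category with simple objects $V_0,V_1,\dots$. Its skein module $\mathrm{Sk}_{SL_2,A}(M)$ is the Kauffman bracket skein module. The subcategory generated by the $V_k$ with $k$ even defines $\mathrm{Sk}_{PGL_2,A}(M)$. Throughout, $\{G,G^\vee\}=\{SL_2,PGL_2\}$.

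**Theorem A.** *For every closed connected oriented 3-manifold $M$ and every irrational $\tau>0$,*
$$\mathrm{Sk}_{G,\ \exp(\pi i\tau/2)}(M)\ \cong\ \mathrm{Sk}_{G^\vee,\ \exp(-\pi i/2\tau)}(M).$$
*In particular, the $SL_2$ and $PGL_2$ skein modules of $M$ over $\mathbb Q(A)$ have the same dimension.*

A second proposed model for the state space is the cohomology of the Donaldson–Thomas perverse sheaf $\varphi$ of [BBBJ] on the stack $\mathrm{Loc}_G(M)$ of local systems. Langlands duality has also been conjectured for this cohomology, and Kaubrys [K] proved it as a graded isomorphism for $T^3$ and $SL_p$, $p$ prime. Safronov's version for BPS cohomology is stated in [D]. Let $\varphi^\#$ be the perverse pullback of $\varphi$ to $\mathrm{Hom}(\pi_1M,G)$. Gunningham and Safronov conjectured that $\dim H^0(\varphi^\#)$ is the generic skein dimension [GS, Conjecture D].

**Theorem B.** *There is a closed oriented graph manifold $M$ such that, for any orientation data,*
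$$H^0(\mathrm{Loc}_{SL_2}(M),\varphi)=0\quad\text{and}\quad H^0(\mathrm{Loc}_{PGL_2}(M),\varphi)\ne0 .$$
*Thus Langlands duality fails for graded Donaldson–Thomas cohomology and for BPS cohomology. Moreover, [GS, Conjecture D] fails on $M$ for at least one of the two groups.*

**Method.** As in [GJS], a Heegaard splitting writes the skein module as a tensor product of two handlebody modules. We construct a space $D$ with commuting actions of the $G$-skein algebra at $\tau$ and the $G^\vee$-skein algebra at $1/\tau$. The main step, Theorem 8, says that derived tensor product with $D$ takes every handlebody module for $G$ to the corresponding module for $G^\vee$. Theorem A follows by computing one triple tensor product in two orders.

The commuting actions come from Faddeev's modular double [F], and $D$ is dual to a Schwartz space of the kind introduced by Fock and Goncharov [FG]. Proposition 5 is a version of their invariance theorem, which we prove in the form needed. Modularity of $q$-difference modules is also the theme of [GW]. The main new ingredients are the localization property of $D$ (Proposition 6) and the recognition of a handlebody module from a single quantum torus (Lemmas 3 and 4). We treat only rank one, and do not claim that the isomorphism is independent of the Heegaard splitting.

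## 2. Skein modules as tensor products

In Sections 2 and 3, fix $A^{1/2}$ of modulus one and not a root of unity.

### 2.1 Muller's algebra

Let $\Sigma$ be a compact oriented surface of genus $g\ge1$ with one boundary circle, and put $n=3g$. Mark two boundary points $p,p'$, which divide the boundary into arcs $d,d'$. An *arc* is a simple noncontractible arc with ends at marked points, up to isotopy. A triangulation $\Delta$ has $6g+1$ arcs, including $d$ and $d'$. Any two triangulations are related by flips.

Let $\mathcal A^+$ be Muller's skein algebra of $\Sigma$. It is spanned by diagrams whose strands may end at marked points. The relations are the Kauffman relations, the vanishing of contractible arcs, and a factor $A^{\pm1}$ for exchanging the heights of two consecutive ends. The product stacks the first factor on top.

We use the following facts from [Mu, §§3, 4, 6, 7]. See [LP, §6] for general coefficient domains.

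**(M1)** Simple multicurves form a basis. The product of two noncrossing multicurves is a power of $A^{1/2}$ times their union. Reflection gives an antilinear anti-involution $*$ fixing this basis.

**(M2)** Let $r\in\mathcal A^+$. For an arc $x$ and large $k$, the element $x^kr$ is a combination of multicurves not crossing $x$. For a triangulation $\Delta$, some monomial in $\Delta$ times $r$ is a polynomial in $\Delta$.

**(M3)** The orientation linearly orders the ends of $\Delta$ at each marked point. Define $4\omega(x,y)$ by summing over pairs consisting of an end of $x$ and an end of $y$ at the same point, with sign $+1$ if the end of $y$ comes later and $-1$ if it comes earlier. Let $T_\Delta$ be the quantum torus with basis $X^v$, $v\in\mathbb Z^\Delta$, and product
$$X^vX^w=A^{2\omega(v,w)}X^{v+w}.$$
Then $x\mapsto X^x$ embeds $\mathcal A^+$ in $T_\Delta$, which is its Ore localization at $\Delta$.

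**(M4)** Suppose $x\in\Delta$ is a diagonal of a quadrilateral with consecutive sides $s_1,\dots,s_4$, not necessarily distinct. The other diagonal is
$$x'=X^w+X^{w+y},\qquad w=s_1+s_3-x,\quad y=s_2+s_4-s_1-s_3 .$$

These algebras are graded by the number $\deg$ of ends at $p$, and by the class in $H_1(\Sigma,\{p,p'\};\mathbb Z/2)$. An element is *even* if this class is zero. Put
$$\Lambda_{SL_2}=\{v\in\mathbb Z^\Delta:\deg v=0\},\qquad \Lambda_{PGL_2}=\{v\in\Lambda_{SL_2}:v\text{ even}\}.$$

**Lemma 1.** *We have $\omega(d+d',\cdot)=0$. In (M4), $\omega(y,v)=\pm v_x$. The form $\omega$ is a perfect pairing $\Lambda_{SL_2}\times\Lambda_{PGL_2}\to\mathbb Z$.*

*Proof.* Given $v$, weight each end of an arc $x$ by $v_x$. At one marked point, the first and last ends together contribute $v_{\rm last}-v_{\rm first}$ to $4\omega(d+d',v)$. The arcs $d,d'$ exchange roles at the other point. This proves the first claim.

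For a corner $\kappa$ of a triangle, let $a_\kappa(v)$ be the weight after $\kappa$ minus the weight before $\kappa$, at its marked point. An end of $x$ immediately before $\kappa$ contributes $a_\kappa(v)+v_x$ to $4\omega(x,v)$. An end immediately after $\kappa$ contributes $a_\kappa(v)-v_x$. A side of a triangle precedes one of its two corners $\kappa,\kappa'$ and follows the other, so $4\omega(x,\cdot)=a_\kappa+a_{\kappa'}$.

Let $h_\kappa$ be the sum of the two sides at $\kappa$ minus the opposite side. It follows that
$$\omega(h_\kappa,\cdot)=a_\kappa/2 .$$
If an end of $x$ separates consecutive corners $\kappa,\kappa'$, then $h_\kappa-h_{\kappa'}=\pm y$ and $a_\kappa-a_{\kappa'}=2v_x$. This proves the second claim.

The even vectors are generated by doubled arcs and boundaries of triangles, hence by the $h_\kappa$. For $v\in\Lambda_{SL_2}$, the total weight is zero at $p$ and even at $p'$. So every $a_\kappa(v)$ is even, and the pairing is integral.

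Each coordinate $v_x$ with $x$ interior is represented by $\pm y\in\Lambda_{PGL_2}$. On $\Lambda_{SL_2}$, the coordinates $v_d,v_{d'}$ are represented up to sign by $h_\kappa-d-d'\in\Lambda_{PGL_2}$, where $\kappa$ is the first or last corner at $p$. Thus $\Lambda_{PGL_2}\to\mathrm{Hom}(\Lambda_{SL_2},\mathbb Z)$ is onto. The ranks agree, so it is an isomorphism. ∎

The element $z=dd'$ is therefore central. Put $\mathcal A=\mathcal A^+[z^{-1}]$. Let $R_{SL_2}$ be its degree-zero part and $R_{PGL_2}$ its even degree-zero part. Let $T_G\subset T_\Delta$ be spanned by the $X^v$ with $v\in\Lambda_G$.

Let $F$ be either one interior arc of $\Delta$ or all of $\Delta$. Write $s=\sum_{x\in F}x$ and set
$$v_F=4s-2\deg(s)(d+d'),\qquad f=f_F=X^{v_F}\in R_{PGL_2}.$$
By (M1), (M2) and reflection:

**(O)** For $r\in\mathcal A$ and large $k$, the element $f^kr$ is a sum of elements of $\mathcal A$ each commuting with $f$ up to a power of $A$. Hence, given $m$, we have $f^kr\in\mathcal Af^m$ and $rf^k\in f^m\mathcal A$ for large $k$.

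So the powers of $f$ form an Ore set in $\mathcal A$ and in $R_G$, and $R_G[f_\Delta^{-1}]=T_G$.

### 2.2 Gluing

A *cut system* is a set of $g$ disjoint simple closed curves in $\Sigma$ with connected complement. Given cut systems $\alpha,\beta$, attach 2-handles to $\Sigma\times[0,1]$ along $\beta\times\{0\}$ to obtain a handlebody $H_\beta$, or along $\alpha\times\{1\}$ to obtain $H_\alpha^\dagger$. Attaching both sets gives the complement $M^\circ$ of a ball in a closed manifold $M=M(\alpha,\beta)$. Every closed connected oriented 3-manifold arises this way, and $M(\beta,\alpha)$ is $M$ with the opposite orientation.

For any of these manifolds $Y$ with boundary, put
$$\mathrm{Sk}_G^+(Y)=\bigoplus_{k,k'}\mathrm{Sk}_G(Y;k,k').$$
Here the boundary points $(p,\frac12),(p',\frac12)$ are coloured $V_k,V_{k'}$, with $k,k'$ even for $PGL_2$. Imposing a Jones–Wenzl projector is the same as killing caps between adjacent endpoints. So $\mathrm{Sk}^+_{SL_2}(\Sigma\times[0,1])=\mathcal A^+$ by (M1).

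This algebra surjects onto $\mathrm{Sk}^+_{SL_2}(H_\beta)$ and $\mathrm{Sk}^+_{SL_2}(H_\alpha^\dagger)$. By stacking, the kernels are a left ideal $I_\beta$ and a right ideal $I_\alpha^\dagger=I_\alpha^*$. Define
$$N_{\beta,G}=R_G/(R_G\cap I_\beta[z^{-1}]),\qquad N^\dagger_{\alpha,G}=R_G/(R_G\cap I^\dagger_\alpha[z^{-1}]).$$
We write $\varnothing$ for the class of $1$.

**Proposition 2.** $N^\dagger_{\alpha,G}\otimes_{R_G}N_{\beta,G}\cong\mathrm{Sk}_{G,A}(M(\alpha,\beta))$.

*Proof.* Each of $\Sigma\times[0,1]$, $H_\beta$, $H_\alpha^\dagger$ is a thickened trivalent graph with two additional leaves at the marked points. By semisimplicity, admissible colourings of the graph form a basis of $\mathrm{Sk}_G^+$. The mod 2 class of a colouring is the sum of its odd edges. So for these three manifolds, $\mathrm{Sk}^+_{PGL_2}$ embeds in $\mathrm{Sk}^+_{SL_2}$ as the even part. The kernels for $PGL_2$ are therefore the intersections of $I_\beta$ and $I_\alpha^\dagger$ with the even part of $\mathcal A^+$.

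Skeins and skein relations in $M^\circ$ can be pushed off the cocores of the 2-handles, and a generic isotopy crosses the cocores one at a time. Thus, for either group, $\mathrm{Sk}_G^+(M^\circ)$ is the quotient of $\mathrm{Sk}_G^+(\Sigma\times[0,1])$ by the sum of the two kernels. The tensor product in question is consequently the degree-zero part of $\mathrm{Sk}^+_G(M^\circ)[z^{-1}]$.

We now use the standard encircling argument. Fuse the two points on the boundary sphere into one point coloured $V_j$. A $V_2$-coloured circle around it acts by $q^{j+1}+1+q^{-j-1}$. The circle also slides off over the back of the sphere, so it acts by $q+1+q^{-1}$. Only $j=0$ survives. Hence $\mathrm{Sk}_G(M^\circ;k,k')=0$ for $k\ne k'$, and $r\mapsto rd^k$ identifies $\mathrm{Sk}_{G,A}(M)$ with $\mathrm{Sk}_G(M^\circ;k,k)$.

Finally, $d'-d\in I_\alpha^\dagger$, since the two arcs are isotopic across the top disc of $H_\alpha^\dagger$. So multiplication by $z$ sends $rd^k$ to $rd^{k+2}$ and is bijective between these summands. ∎

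Choosing $\alpha$ with $M=S^3$ shows that $N_{\beta,G}\neq0$.

## 3. Recognizing a handlebody from one quantum torus

Every pair $(\Sigma,\beta)$ has the following model. Divide a disc into $2g$ bigons by arcs $d=d_0,d_1,\dots,d_{2g}=d'$ from $p$ to $p'$. Make a hole in each bigon, and glue hole $2\nu-1$ to hole $2\nu$. The glued circle is $\beta_\nu$. Let $l_j,l_j'$ be the arcs around hole $j$, inside its bigon, based at $p,p'$ respectively. Call these $4g$ arcs the *loops*.

Cutting along the $d_j$ gives $g$ annuli, with two marked points on each boundary circle. In the universal cover of an annulus, number the marked points on both boundary lines by $\mathbb Z$, in the same direction. Let $u_{s,t}$ be the arc joining $s$ on the first line to $t$ on the second, so that $u_{s+2,t+2}=u_{s,t}$. A boundary segment $[s,s+1]$ is one of the $d_j$, and an arc $[s-1,s+1]$ is a loop.

The *adapted triangulation* $\Delta$ consists of the $d_j$ and, in each annulus, the four arcs
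$$u_{0,0},\quad u_{1,0},\quad u_{2,0},\quad u_{2,1}.$$
Let $\mathcal C_\beta$ be the class of left $R_G$-modules on which $f_l$ acts locally nilpotently for every loop $l$. It is closed under subquotients.

**Lemma 3.** *If $0\neq Y\in\mathcal C_\beta$, then $Y[f_\Delta^{-1}]\ne0$.*

*Proof.* Suppose $f_\Delta$ is locally nilpotent on $Y$. The module $\mathcal A\otimes_{R_G}Y$ is nonzero, because $R_G$ is a bimodule summand of $\mathcal A$. Choose a simple subquotient $Z$ of it. By (O), $f_\Delta$ and all loops are locally nilpotent on $Z$.

By (O) and simplicity, each arc acts on $Z$ either injectively or locally nilpotently. In the second case call it *null*. We show that no arc of $\Delta$ is null, which is a contradiction.

*Step 1: no $d_j$ is null.* The arc $d_0$ is invertible. The loops $l_j,l_j'$ cross twice. Their four resolutions are $d_{j-1}^2$, $d_j^2$, the union of $d_{j-1},d_j$ with the circle around the hole, and a diagram containing a contractible arc. Hence
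$$l_j'l_j\in\mathbb C^\times d_{j-1}^2+\mathcal Ad_j .$$
Suppose $d_j$ is null. Since $d_j$ and $l_j$ commute up to a scalar, they kill a common nonzero vector. Then $d_{j-1}^2$ kills that vector too, so $d_{j-1}$ is null. Step 1 follows by induction.

*Step 2: if both diagonals $x,x'$ of a quadrilateral are null, each pair of opposite sides contains a null arc.* By (M4), $xx'=P+Q$, where $P,Q$ are nonzero multiples of the products of opposite sides. By Lemma 1, $P$ and $Q$ commute, and conjugation by $x$ rescales them by scalars with ratio $q^{\pm1}$. After possibly exchanging $P$ and $Q$, we have, up to nonzero scalars,
$$x^kx'^k=\prod_{j=0}^{k-1}(P+q^jQ),\qquad x'^kx^k=\prod_{j=1}^{k}(P+q^{-j}Q).$$
Both products kill any given vector when $k$ is large. They are coprime binary forms, so the ideal they generate contains powers of $P$ and of $Q$. Thus $P$ and $Q$ are locally nilpotent, and each has a null factor.

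*Step 3: no $u_{s,t}$ is null.* Suppose one is. Apply Step 2 to the quadrilateral with diagonals $u_{s,t}$ and the loop $[s-1,s+1]$. By Step 1, both $u_{s\pm1,t}$ are null. Similarly both $u_{s,t\pm1}$ are null. So all the arcs $u$ in this annulus are null. But the quadrilateral with diagonals $u_{0,1},u_{1,0}$ has a pair of opposite sides among the $d_j$. This contradicts Steps 1 and 2. ∎

Let $\mu_\nu=u_{2,0}-u_{0,0}\in\mathbb Z^\Delta$, taken in the $\nu$-th annulus. The $n$ vectors $d_j-d_{j-1}$ and $\mu_\nu$ lie in $\Lambda_{SL_2}$ and extend to a basis of $\mathbb Z^\Delta$. Let $W$ be their real span.

**Lemma 4.** *The form $\omega$ vanishes on $W$. There are signs $\varepsilon_\nu$, independent of $A$, with the following property. Define a character $\chi$ of $\Lambda_{SL_2}\cap W$ by*
$$\chi(d_j-d_{j-1})=1,\qquad\chi(\mu_\nu)=-A^{2\varepsilon_\nu}.$$
*Then $N_{\beta,G}$ is, up to isomorphism, the unique module in $\mathcal C_\beta$ whose localization at $f_\Delta$ is the simple module*
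$$L_G=T_G\Big/\sum_{v\in\Lambda_G\cap W}T_G\,(X^v-\chi(v)).$$

*Proof.* In $H_\beta$ each hole is capped by a disc. So every loop kills $\varnothing$, and $d_j\varnothing=d_{j-1}\varnothing$. By (O), $N_{\beta,G}\in\mathcal C_\beta$. By Lemma 3, $\varnothing$ remains nonzero after localization. The $d_j$ commute, so $X^{d_j-d_{j-1}}\varnothing=\varnothing$.

In the $\nu$-th annulus write $u=u_{0,0}$ and $u_\pm=u_{\pm2,0}$. Resolving one crossing gives a sign $\varepsilon=\varepsilon_\nu$ with
$$\beta_\nu u=A^\varepsilon u_++A^{-\varepsilon}u_-,\qquad u\beta_\nu=A^{-\varepsilon}u_++A^\varepsilon u_- .$$
Comparing $u(\beta_\nu u)$ with $(u\beta_\nu)u$ gives $uu_+=A^{-2\varepsilon}u_+u$. Hence $u^{-1}u_+=A^\varepsilon X^{\mu_\nu}$.

The curve $\beta_\nu$ bounds a disc in $H_\beta$, and twisting along this disc changes $u$ by one unit of framing. So $u_\pm\varnothing=\kappa^{\pm1}u\varnothing$ with $\kappa\in\{-A^3,-A^{-3}\}$. Since $\beta_\nu\varnothing=-(A^2+A^{-2})\varnothing$, the formula for $u\beta_\nu$ forces $\kappa=-A^{3\varepsilon}$. Thus $X^{\mu_\nu}\varnothing=-A^{2\varepsilon}\varnothing$.

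Our $n$ monomials have a common eigenvector, so they commute and $\omega|_W=0$. By Lemma 1, $W$ is Lagrangian in $\Lambda_G\otimes\mathbb R$.

The module $L_G$ has a basis indexed by $\Lambda_G/(\Lambda_G\cap W)$. These basis vectors are joint eigenvectors for the $X^v$, $v\in\Lambda_G\cap W$, with distinct characters. Monomials permute their lines transitively. So $L_G$ is simple, and its nonzero quotient $N_{\beta,G}[f_\Delta^{-1}]$ equals $L_G$.

Finally, let $Y\in\mathcal C_\beta$ have localization $L_G$. Exactness of localization and Lemma 3 show that $Y$ is simple and embeds in $L_G$. Any two such submodules intersect nontrivially, because every vector of $L_G$ is sent into both by a large power of $f_\Delta$. Hence they coincide. ∎

## 4. The duality bimodule

Fix $0<b<1$ with $b^2$ irrational, and set
$$A^{1/2}=e^{\pi ib^2/4},\qquad\tilde A^{1/2}=e^{\pi ib^{-2}/4}.$$
A tilde denotes an object defined at $\tilde A$.

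### 4.1 Definition

Let $\Delta$ be any triangulation. By Lemma 1, $V=\mathbb R^\Delta/\mathbb R(d+d')$ is symplectic of dimension $2n$. Its Schrödinger representation on a Hilbert space $\mathcal H$ gives self-adjoint operators $\hat v$ with $[\hat v,\hat w]=i\omega(v,w)/2\pi$. Put $E(v)=e^{2\pi\hat v}$. Let $\mathcal T$ be the common domain of all $E(v)$, with the seminorms $\|E(v)\psi\|$.

Given a basis $v_1,\dots,v_n$ of a Lagrangian, we may take $\mathcal H=L^2(\mathbb R^n)$ and $\hat v_k=t_k$. By the Paley–Wiener theorem, $\mathcal T$ is then the Fréchet space of entire functions satisfying
$$\sup_{|\operatorname{Im}t|\le r}e^{r|t|}|\psi(t)|<\infty\quad\text{for all }r .$$

A *multiplier* is an entire function of one variable with at most exponential growth on each horizontal strip. For a multiplier $m$, the operator $m(\hat v)$ preserves $\mathcal T$, and
$$E(v)E(w)=e^{\pi i\omega(v,w)}E(v+w),\qquad E(w)\,m(\hat v)=m(\hat v+i\omega(w,v))\,E(w).\tag{1}$$

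These operators extend by duality to the space $\mathcal T'\supset\mathcal H$ of continuous antilinear functionals on $\mathcal T$. The space $\mathcal T$ is a core for each $E(v)$. So, for $\psi\in\mathcal H$, the distribution $E(v)\psi$ lies in $\mathcal H$ exactly when $\psi$ is in the domain of the self-adjoint operator $E(v)$.

By (1), the formulas
$$X^v\mapsto E(bv),\qquad\tilde X^v\mapsto E(v/b)$$
define actions of $T_\Delta$ and $\tilde T_\Delta$ on $\mathcal T'$, satisfying
$$X^v\tilde X^w=e^{2\pi i\omega(v,w)}\tilde X^wX^v.\tag{2}$$

Let $\mathcal B$ be the free product of $\mathcal A$ and $\tilde{\mathcal A}$. Define
$$S=S_\Delta=\{\psi\in\mathcal H: r\psi\in\mathcal H\text{ for all }r\in\mathcal B\},$$
with seminorms $\|r\psi\|$. Let $D$ be the space of continuous antilinear functionals on $S$. It is a left $\mathcal B$-module by $(r\lambda)(\psi)=\lambda(r^*\psi)$. By (2) and Lemma 1, **the actions of $R_G$ and $\tilde R_{G^\vee}$ on $D$ commute.**

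### 4.2 Independence of the triangulation

We use Faddeev's quantum dilogarithm $\Phi=\Phi_b$; see [F] and the appendix of [AK]. It is meromorphic and has modulus one on $\mathbb R$. For $a=b^{\pm1}$ it satisfies
$$\Phi(t-ia/2)=(1+e^{2\pi at})\,\Phi(t+ia/2).$$
Its poles lie on the ray $i[\frac{b+b^{-1}}2,\infty)$ and its zeros on the opposite ray. Both $\Phi$ and $\Phi^{-1}$ grow at most exponentially at infinity in horizontal strips.

**Proposition 5.** *Up to isomorphism, the topological $\mathcal B$-module $S_\Delta$, and hence $D$, is independent of $\Delta$.*

*Proof.* Let $\Delta'$ be obtained by flipping $x$, and write $x'=X^w+X^{w+y}$ as in (M4). By Lemma 1, $\sigma=\omega(y,w)$ is $\pm1$, and $\omega(y,u)=0$ for $u\in\Delta\setminus\{x\}$. Identify $\mathbb Z^{\Delta'}$ with $\mathbb Z^\Delta$ by $x'\mapsto w$. This preserves $\omega$, because $x'$ and $X^w$ have the same commutation relations with the other arcs.

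We now have two actions of $\mathcal B$ on $\mathcal T'$. Write $r\psi$ for the action from $\Delta$ and $r\circ\psi$ for the action from $\Delta'$. Let $K$ be the unitary operator $\Phi(\hat y)^\sigma$.

Choose coordinates in which $\hat y=t_1$ and $E(aw)$ shifts $t_1$ by $-i\sigma a$. The function $\Phi^\sigma$ has no poles in the direction of this shift. Its functional equation therefore gives, for $\phi\in\mathcal T$ and $a=b^{\pm1}$,
$$K\phi\in\operatorname{dom}E(aw),\qquad E(aw)K\phi=K\big(E(aw)+E(aw+ay)\big)\phi.\tag{3}$$

Let $\psi\in S_\Delta$. We claim that
$$K(u\psi)=u\circ K\psi\tag{4}$$
for every arc $u\in\Delta'$, regarded in either algebra. For $u\ne x'$ this holds because $K$ commutes with $E(b^{\pm1}u)$.

Next take $u=x'\in\mathcal A$. Since $b<(b+b^{-1})/2$, the function $K^{-1}\phi$ is holomorphic on a neighbourhood of $|\operatorname{Im}t_1|\le b$, and it decays there faster than any exponential. Convolving in $t_1$ with a Gaussian approximate identity gives $\eta_k\in\mathcal T$. These converge to $K^{-1}\phi$ in exponentially weighted $L^2$ norms on each line of that strip. By the functional equation, $x'\eta_k\to K^{-1}E(bw)\phi$. Passing to the limit in $\langle x'\psi,\eta_k\rangle=\langle\psi,x'\eta_k\rangle$ gives
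$$\langle K(x'\psi),\phi\rangle=\langle K\psi,E(bw)\phi\rangle,$$
which is (4).

Iterating this case shows that $K\psi\in\operatorname{dom}E(kbw)$ for all $k\ge0$. By the spectral theorem, $K\psi\in\operatorname{dom}E(w/b)$. Now (3) gives
$$\langle\tilde x'\psi,\phi\rangle=\langle K\psi,E(w/b)K\phi\rangle=\langle K^{-1}E(w/b)K\psi,\phi\rangle .$$
This is (4) for $\tilde x'$, and the claim is proved.

Equation (4) extends to polynomials in $\Delta'$. For $r$ in either algebra, (M2) gives $mr=P$, with $m$ a monomial and $P$ a polynomial in $\Delta'$. Then
$$m\circ K(r\psi)=K(P\psi)=m\circ(r\circ K\psi).$$
The operator $m\,\circ$ is invertible on $\mathcal T'$, so $K(r\psi)=r\circ K\psi$. Thus $K$ maps $S_\Delta$ into $S_{\Delta'}$, intertwines $\mathcal B$, and preserves the seminorms.

The reverse flip has the same $y$, with $x$ in place of $w$. Since $\omega(y,x)=-\sigma$, its intertwiner is $K^{-1}$. So $K$ is an isomorphism. ∎

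### 4.3 Localization

Let $F\subset\Delta$ and $f,\tilde f$ be as in (O). Let $\mathcal B_F$ be the algebra of operators on $\mathcal T'$ generated by $\mathcal B$, $f^{-1}$ and $\tilde f^{-1}$. Define $S_F\subset S$ and its antidual $D_F$ by using $\mathcal B_F$ in place of $\mathcal B$. Both $f$ and $\tilde f$ act invertibly on $D_F$.

For $F=\Delta$, the algebra $\mathcal B_F$ contains every $X^v$ and $\tilde X^v$. In this case (1) and the spectral theorem give $S_F=\mathcal T$ and $D_F=\mathcal T'$.

The next result says that localizing on one side of the duality also localizes on the other.

**Proposition 6.** *Restriction induces isomorphisms $D[f^{-1}]\cong D_F\cong D[\tilde f^{-1}]$.*

*Proof.* Write $t=\hat v_F$, and let $\theta$ be either $f$ or $\tilde f$. Then $\theta=e^{at}$ and $f\tilde f=e^{\kappa t}$ for some $a,\kappa>0$. We must show that every element of the kernel or cokernel of $D\to D_F$ is killed by a power of $\theta$.

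Since $\omega(v_F,\mathbb Z^\Delta)\subset\mathbb Z$, the operator $f$ commutes with $\tilde{\mathcal A}$ and $\tilde f$ commutes with $\mathcal A$. So (O) has two consequences.

(i) Every element of $\mathcal B_F$ has the form $e^{-k\kappa t}s$ with $s\in\mathcal B$. Given $s\in\mathcal B$ and $m$, the operator $\theta^{-m}s\theta^N$ comes from $\mathcal B$ for large $N$.

(ii) Every element of $\mathcal B_F$ is a finite sum of *homogeneous* elements $h\in\mathcal B_F$. This means that, for some real $\eta$, we have $h\,m(t)=m(t+i\eta)\,h$ for all multipliers $m$.

To see (ii), note that an element of a quantum torus commuting with $X^{v_F}$ up to a scalar is a combination of monomials $X^w$ with a single value of $\omega(w,v_F)$. Such an element is homogeneous by (1), and products of homogeneous elements are homogeneous.

*Cokernel.* By (i), a functional $\lambda\in D_F$ is bounded by a multiple of a finite sum of seminorms $\|e^{-k\kappa t}s\psi\|$. If $ma\ge k\kappa$, the spectral theorem gives
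$$\|e^{-k\kappa t}s\psi\|\le\|s\psi\|+\|\theta^{-m}s\psi\|\qquad(\psi\in S_F).$$
Replace $\psi$ by $\theta^N\psi$. For large $N$, (i) shows that $\theta^N\lambda$ is continuous for the topology induced from $S$. By Hahn–Banach it extends to $S$.

*Kernel.* Use the multipliers
$$\gamma_c(t)=\pi^{-1/2}\int_{-\infty}^{t+c}e^{-\xi^2}d\xi .$$
On each horizontal line they are bounded uniformly in $c\in\mathbb R$, and tend pointwise to $1$ as $c\to\infty$. Each decays faster than any exponential as $\operatorname{Re}t\to-\infty$.

Let $\psi\in S$, and let $h=e^{-k\kappa t}s$ be homogeneous. Then
$$h\gamma_c(t)\psi=\gamma_c(t+i\eta)e^{-k\kappa t}\,s\psi$$
is a bounded function of $t$ applied to a vector of $\mathcal H$. By (ii), $\gamma_c(t)S\subset S_F$.

If $aN\ge k\kappa$, then $h\theta^N\psi$ is a scalar multiple of $e^{(aN-k\kappa)t}s\psi$. This lies in $\mathcal H$, since $s\psi$ is in the domain of every positive power of $\theta$. Dominated convergence gives
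$$h(1-\gamma_c(t))\theta^N\psi=(1-\gamma_c(t+i\eta))\,h\theta^N\psi\longrightarrow0\quad\text{in }\mathcal H.$$

Now suppose $\lambda\in D$ vanishes on $S_F$. It is bounded in terms of finitely many seminorms $\|r\psi\|$. Choose $N$ large enough for all homogeneous summands of these $r$. Then, for every $\psi\in S$,
$$\lambda(\theta^N\psi)=\lim_{c\to\infty}\lambda(\gamma_c(t)\theta^N\psi)=0 .$$
So $\theta^N\lambda=0$. ∎

### 4.4 A Koszul computation

Identify $\mathcal T'$ with the linear dual of $\mathcal T$ using the involution $\phi(t)\mapsto\overline{\phi(\bar t)}$. For $c\in\mathbb C^n$, let $\delta_c\in\mathcal T'$ be evaluation at $c$, so that $t_k\delta_c=c_k\delta_c$.

**Lemma 7.** *Let $a>0$ and $c\in\mathbb C^n$. The Koszul homology of the operators $g_k=e^{2\pi at_k}-e^{2\pi ac_k}$ on $\mathcal T'$ vanishes outside degree $n$. In degree $n$ it is their joint kernel, which has basis $\delta_{c+i\eta/a}$, $\eta\in\mathbb Z^n$.*

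*Proof.* For a Fréchet space $U$, let $\mathcal T(\mathbb C;U)$ be the one-variable test space with values in $U$. Put $\zeta_j=c_1+ij/a$. We claim that evaluation at the $\zeta_j$ gives an exact sequence
$$0\to\mathcal T(\mathbb C;U)\xrightarrow{\,g_1\,}\mathcal T(\mathbb C;U)\to\prod_{j\in\mathbb Z}U\to0 .$$

The zeros of $g_1$ are the $\zeta_j$, and they are simple. On any horizontal strip, $|g_1|$ is bounded below outside small discs around finitely many zeros. This gives exactness at the first two terms.

For surjectivity, let $(u_j)$ be given, and set
$$\phi_j(t)=\frac{g_1(t)\,e^{-(t-\zeta_j)^2}}{g_1'(\zeta_j)(t-\zeta_j)}.$$
Consider $\sum_j u_j\phi_j(t)e^{-is_j(t-\zeta_j)}$, with $s_j$ real and of the same sign as $\operatorname{Im}\zeta_j$. On the strip $|\operatorname{Im}t|\le|\operatorname{Im}\zeta_j|-1$, the last factor has modulus at most $e^{-|s_j|}$. If $|s_j|$ grows fast enough, the series converges in every seminorm. Its value at $\zeta_j$ is $u_j$. This proves the claim.

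Apply the claim one variable at a time. It shows that $g_1,\dots,g_n$ is a regular sequence on $\mathcal T$, with quotient $\prod_{\mathbb Z^n}\mathbb C$. The augmented Koszul complex is therefore an exact complex of Fréchet spaces. Its continuous dual is exact by the open mapping and Hahn–Banach theorems. The dual of $\prod_{\mathbb Z^n}\mathbb C$ is $\bigoplus_{\mathbb Z^n}\mathbb C$, and dualizing reverses the Koszul degree. ∎

## 5. Proof of Theorem A

All tensor products and Tor groups in this section are algebraic. Write $R=R_G$ and $\tilde R=\tilde R_{G^\vee}$, and omit the groups from the notation for their modules.

**Theorem 8.** *For every cut system $\alpha$,*
$$\mathrm{Tor}_n^R(N_\alpha^\dagger,D)\cong\tilde N_\alpha\ \text{ as }\tilde R\text{-modules},\qquad \mathrm{Tor}_n^{\tilde R}(\tilde N_\alpha^\dagger,D)\cong N_\alpha\ \text{ as }R\text{-modules}.$$
*The Tor groups in all other degrees vanish.*

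*Proof.* Put $Y_j=\mathrm{Tor}_j^R(N_\alpha^\dagger,D)$. By Proposition 5 we may compute $D$ in any triangulation. Ore localization is exact, so Proposition 6 gives
$$Y_j[\tilde f_F^{-1}]\cong\mathrm{Tor}_j^R(N_\alpha^\dagger,D_F)\cong\mathrm{Tor}_j^{R[f_F^{-1}]}\big(N_\alpha^\dagger[f_F^{-1}],D_F\big).\tag{5}$$

First let $F$ be one of the loops for $\alpha$, in any triangulation containing it. By Lemma 4 and reflection, $N_\alpha^\dagger[f_F^{-1}]=0$. So $\tilde f_F$ is locally nilpotent on $Y_j$. Hence every $Y_j$ belongs to $\tilde{\mathcal C}_\alpha$.

Next let $F=\Delta$ be adapted to $\alpha$. By Lemma 4 and reflection,
$$N_\alpha^\dagger[f_\Delta^{-1}]=T_G\Big/\sum_{v\in\Lambda_G\cap W}\big(X^v-\overline{\chi(v)}\big)T_G .$$
Choose a basis $v_1,\dots,v_n$ of $\Lambda_G\cap W$, and coordinates $t_k=\hat v_k$. The torus $T_G$ is free over the Laurent polynomial ring in the $X^{v_k}$. So (5) is the Koszul homology of the operators $e^{2\pi bt_k}-\overline{\chi(v_k)}$ on $\mathcal T'$.

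Define a linear map $c:W\to\mathbb C$ by
$$c(d_j-d_{j-1})=0,\qquad c(\mu_\nu)=\tfrac i2\,\varepsilon_\nu(b^{-1}-b).$$
Then $e^{2\pi bc(\mu_\nu)}=-A^{-2\varepsilon_\nu}$ and $e^{2\pi c(\mu_\nu)/b}=-\tilde A^{2\varepsilon_\nu}$. Thus, on $\Lambda_{SL_2}\cap W$,
$$e^{2\pi b\,c(v)}=\overline{\chi(v)},\qquad e^{2\pi c(v)/b}=\tilde\chi(v).\tag{6}$$
Regard $c$ as the point $(c(v_k))\in\mathbb C^n$. By Lemma 7, $Y_j[\tilde f_\Delta^{-1}]=0$ for $j\neq n$, and $Y_n[\tilde f_\Delta^{-1}]$ has basis $\delta_{c+i\eta/b}$, $\eta\in\mathbb Z^n$.

For $w\in\Lambda_{G^\vee}$, equation (1) shows that $\tilde X^w\delta_c$ is a nonzero multiple of $\delta_{c+i\eta/b}$, where $\eta_k=-\omega(w,v_k)$. Every $\eta$ occurs, by Lemma 1 and because $\Lambda_G\cap W$ is a direct summand of $\Lambda_G$. So $\delta_c$ generates the localized module over $\tilde T_{G^\vee}$.

By (6), $\delta_c$ satisfies the defining relations of the simple module $\tilde L_{G^\vee}$. Therefore $Y_n[\tilde f_\Delta^{-1}]\cong\tilde L_{G^\vee}$. Lemma 3 now gives $Y_j=0$ for $j\ne n$, and Lemma 4 gives $Y_n\cong\tilde N_\alpha$.

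For the second assertion, exchange the two algebras and replace $b$ by $b^{-1}$ and $c$ by $-c$ in this argument. Proposition 6 and Lemma 7 cover both cases. ∎

*Proof of Theorem A.* Suppose first that $\tau<1$, and put $b=\sqrt\tau$. Write $M=M(\alpha,\beta)$. Choose free resolutions $P\to N_\alpha^\dagger$ over $R$ and $\tilde P\to\tilde N_\beta^\dagger$ over $\tilde R$. Since the two actions on $D$ commute, we have a first-quadrant double complex
$$(P\otimes_{\mathbb C}\tilde P)\otimes_{R\otimes\tilde R}D .$$
By Theorem 8, each of its two spectral sequences is concentrated on one line. Computing the total homology in degree $n+j$ in both ways gives
$$\mathrm{Tor}_j^R(N_\alpha^\dagger,N_\beta)\ \cong\ \mathrm{Tor}_j^{\tilde R}(\tilde N_\beta^\dagger,\tilde N_\alpha)\qquad\text{for all }j\ge0.$$

For $j=0$, Proposition 2 identifies this with
$$\mathrm{Sk}_{G,A}(M(\alpha,\beta))\cong\mathrm{Sk}_{G^\vee,\tilde A}(M(\beta,\alpha)).$$
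Reversing the orientation inverts the parameter, so the right side is $\mathrm{Sk}_{G^\vee,\tilde A^{-1}}(M)$, as required. For $\tau>1$, apply this result to $1/\tau$, the group $G^\vee$, and $M$ with the opposite orientation.

For all but countably many $\tau$, both $A$ and $\tilde A$ are transcendental. Both skein modules are then obtained from the generic ones by extension of fields. So the generic dimensions agree. ∎

## 6. Proof of Theorem B

The construction is in the spirit of Motegi's examples [Mo]. The exterior of the $(2,5)$ torus knot has group $\Gamma=\langle x,y\mid x^2=y^5\rangle$. Its peripheral subgroup has as a basis the meridian $\mu=y^{-2}x$ and the central element $h=x^2$.

The orientable twisted interval bundle over the Klein bottle has group $\langle c,\lambda\mid c\lambda c^{-1}=\lambda^{-1}\rangle$, with peripheral basis $c^2,\lambda$. Glue the two manifolds by $\mu=c^2$ and $h=\lambda c^2$. The resulting manifold $M$ has
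$$\pi=\pi_1M=\langle x,y,c\mid x^2=y^5,\ \mu=c^2,\ chc^{-1}=h^{-1}\mu^2\rangle .$$
In homology $h=10\mu=20c$, so $H_1(M)=\mathbb Z/36$.

**Representations.** Let $\rho:\pi\to G$. If $\rho(\Gamma)$ is abelian, it is generated by $\rho(\mu)$, and $\rho(\pi)$ is cyclic. For each group there are 19 conjugacy classes of cyclic representations, of which 17 have a maximal torus as stabilizer. The other two are central for $SL_2$. For $PGL_2$, they are the trivial representation and one of order two.

Suppose $\rho(\Gamma)$ is nonabelian. Since $H^2(\Gamma;\mathbb Z/2)=0$, the restriction $\rho|_\Gamma$ lifts to $SL_2$. Noncentral elements of $SL_2$ have abelian centralizers, so $\rho(h)$ is central in $G$. The last relation then gives $\rho(\mu)^2=1$.

For $SL_2$ this makes $\rho(\mu)$ central. That is impossible, because $\mu$ normally generates $\Gamma$.

For $PGL_2$, the restriction is a faithful representation of $\Gamma/\langle\!\langle h,\mu^2\rangle\!\rangle$, the dihedral group of order 10. There are two conjugacy classes of these. As Möbius transformations, $x$ acts by $t\mapsto1/t$ and $y$ by $t\mapsto e^{2\pi ik/5}t$, with $k=1$ or $2$. To extend to $\pi$, choose $\rho(c)$ among the two square roots of the involution $\rho(\mu)$. The centralizer $\{t\mapsto\pm t\}$ of the dihedral group exchanges these choices. So there are exactly two noncyclic conjugacy classes, both with trivial stabilizer.

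All these representations are completely reducible. The finitely many orbits are therefore closed, and they are the connected components of $\mathrm{Hom}(\pi,G)$.

For cyclic $\rho$, the adjoint representation is a sum of characters $\xi$ of $\pi$. We have $H^1(\pi;\mathbb C)=0$. A nonzero class in $H^1(\pi;\mathbb C_\xi)$ with $\xi\neq1$ would give a nonabelian representation into a Borel subgroup of $PGL_2$, and there are none. Thus $H^1(\pi;\operatorname{ad}\rho)=0$, and the cyclic components are smooth.

**Cohomology.** We use two standard properties of $\varphi$ [BBBJ], valid for any orientation data. On a smooth component it is a rank-one local system shifted by the dimension. At an isolated point with trivial stabilizer it is the vanishing cohomology of an isolated critical point, which is nonzero and lies in degree zero.

The stack $\mathrm{Loc}_{SL_2}(M)$ consists of two copies of $BSL_2$ and 17 copies of $B\mathbb G_m$. On these, $\varphi$ lies in degrees 3 and 1 respectively, so $H^0=0$. For $PGL_2$, the two noncyclic points give $H^0\ne0$. The BPS sheaf of a semisimple group is the zeroth perverse cohomology of the pushforward of $\varphi$ to the character variety. Here that variety is finite, so BPS cohomology equals this $H^0$.

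Finally, an orbit $O$ contributes its cohomology in degree $\dim_{\mathbb C}O$, with the corresponding local coefficients, to $H^0(\varphi^\#)$. A central point contributes one dimension. An orbit $G/\mathbb G_m\simeq S^2$ also contributes one. A free orbit $PGL_2\simeq\mathbb{RP}^3$ has constant nonzero coefficients and contributes at least one. Hence
$$\dim H^0(\varphi^\#_{SL_2})=2+17=19,\qquad\dim H^0(\varphi^\#_{PGL_2})\ge1+17+2=20 .$$
By Theorem A the two generic skein dimensions are equal, so they cannot both agree with these numbers. ∎
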